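\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mb}{\mathbb{M}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}

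\title{Closed complex hyperbolic manifolds do not fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em closed complex hyperbolic manifold} is a quotient $X=\G\backslash\mathbb{B}^n$ of the unit ball in $\C^n$ by a torsion-free cocompact lattice $\G<\PU(n,1)$. We prove that, in every dimension, $X$ is not homotopy equivalent to the total space of a fiber bundle whose fiber and base are closed manifolds of positive dimension. More generally, $\G$ is not an extension of two nontrivial groups with finite classifying spaces.

Most of the paper is spent on converting such an extension into a holomorphic map from $X$ that has no singular fibers in codimension one. We then show that no such map exists. This last step extends to arbitrary targets a theorem of Koziarz and Mok on maps between ball quotients.
\end{abstract}

\tableofcontents

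\section{Introduction}

In 1977 J{\o}rgensen \cite{Jo} found closed hyperbolic $3$-manifolds that fiber over the circle, and by Agol \cite{Ag} every closed hyperbolic $3$-manifold has a finite cover that does so. Italiano, Martelli and Migliorini \cite{IMM} have since found cusped examples in dimension $5$. In even dimensions the Euler characteristic excludes a circle as the base, but it does not exclude other bases. For instance, it is not known whether a closed real hyperbolic $4$-manifold can be a surface bundle over a surface; see the survey \cite{St}.

The same question can be asked of a closed complex hyperbolic manifold $X$, say of complex dimension $n$. For $n=2$ Kapovich \cite{Ka} showed that $X$ is never a surface bundle (see also Hillman \cite{Hi}): such a bundle could be made holomorphic, which would contradict an inequality of Liu \cite{Liu}. Koziarz and Mok \cite{KM}, answering a question of Siu, proved for all $n$ that $X$ has no holomorphic submersion onto a ball quotient of smaller positive dimension. As far as we know, the topological question has remained open for $n\ge 3$. The difficulty is that the base of a hypothetical fibration need not carry any geometric structure, so that the rigidity theorems for harmonic maps do not apply to it. Our first main result settles the question in all dimensions.

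\begin{theorem}[{\bf Complex hyperbolic manifolds do not fiber}]\label{theorem:fiber}
Let $X$ be a closed complex hyperbolic manifold. Suppose that $F\to E\to B$ is a fibration, that $F$ and $B$ have the homotopy type of connected finite complexes, and that $E$ is homotopy equivalent to $X$. Then $F$ or $B$ is contractible.

In particular, $X$ is not homotopy equivalent to the total space of a fiber bundle whose fiber and base are closed manifolds of positive dimension.
\end{theorem}

We deduce this from a statement about lattices. A group is {\em of type F} if it has a finite classifying space.

\begin{theorem}[{\bf Normal subgroups of type F}]\label{theorem:group}
Let $\G<\PU(n,1)$ be a torsion-free cocompact lattice, and let
\begin{equation}\label{eq:ext}
1\to N\to\G\to Q\to 1
\end{equation}
be an exact sequence in which $N$ and $Q$ are of type F. Then $N$ or $Q$ is trivial.
\end{theorem}

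A strong finiteness condition on $N$ is needed here. Llosa Isenrich and Py \cite{LP} construct, for each $n\ge2$, sequences \eqref{eq:ext} in which $Q=\Z$ and $N$ has a classifying space with finite $(n-1)$-skeleton. We do not know whether the hypothesis on $Q$ can be dropped.

Our second main result concerns holomorphic maps. Let $s:X\to Y$ be a surjective morphism onto a normal projective variety. By its {\em discriminant} we mean the union of the singular locus of $Y$ and the set of critical values of $s$ in the smooth locus $Y_\reg$.

\begin{theorem}[{\bf Singular fibers occur in codimension one}]\label{theorem:critical}
Let $X$ be a closed complex hyperbolic manifold and let $s:X\to Y$ be a surjective morphism onto a normal projective variety with $0<\dim Y<\dim X$. Then the discriminant of $s$ contains a divisor.
\end{theorem}

When $Y$ is a ball quotient this is due to Koziarz and Mok \cite{KM}. Like theirs, our proof rests on a semipositive form of which a certain power must vanish. They obtain that form from the Schwarz lemma. We obtain it from the curvature of $X$ alone, so that no assumption on $Y$ is needed.

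The proof of Theorem~\ref{theorem:group} is by contradiction. In \S\ref{sect:fiber} we let $Q$ act on the cohomology groups $H^*(N,V)$, where $V$ runs over suitable algebraic representations of $\PU(n,1)$. These actions are integral and jointly faithful, and by counting Betti numbers in finite covers we show that they underlie variations of Hodge structure on $X$. In \S\ref{sect:period} we prove that the resulting period map gives an equidimensional morphism $s:X\to Y$ whose fibers and base have the dimensions of $N$ and $Q$. In \S\ref{sect:smooth} a Riemann--Roch computation shows that the discriminant of $s$ contains no divisor. This contradicts Theorem~\ref{theorem:critical}, whose proof in \S\ref{sect:critical} is independent of the rest of the paper.

\section{The cohomology of the fiber}\label{sect:fiber}

From here to the end of \S\ref{sect:smooth} we assume given a sequence \eqref{eq:ext} in which $N$ and $Q$ are nontrivial and of type F. We may replace $\G$ by a subgroup $\G'$ of finite index, with $N$ replaced by $N\cap\G'$.

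Put $X=\G\backslash\mathbb{B}^n$ and $X_N=N\backslash\mathbb{B}^n$, and write $\omega$ for the K\"ahler form of either. Let $p:X\to BQ$ classify the $Q$-cover $X_N\to X$. Representations are complex and finite-dimensional unless we say otherwise, and we identify them with local systems.

Both $N$ and $Q$ are Poincar\'e duality groups, and their dimensions add up to $2n$ \cite{Go}. By Hirzebruch proportionality, $\chi(N)\chi(Q)=\chi(X)\ne0$. So these dimensions are even, say $2k$ for $N$ and $2m$ for $Q$, with
\[
k+m=n,\qquad k\ge1,\qquad m\ge 1.
\]
After passing to finite index we may assume that $N$ and $Q$ are orientable.

\subsection{Regular local systems}

We use the word {\em variation} for a polarizable complex variation of Hodge structure. We need the following standard facts, valid on any smooth projective variety \cite{Si,Zu}.

\begin{description}
\item[(H1)] The local system of a variation is semisimple, and its summands underlie variations. Its cohomology carries a Hodge structure that is compatible with pullback and cup product and satisfies the Hodge--Riemann relations. The Hodge filtration comes from the filtered de Rham complex, whose spectral sequence degenerates at $E_1$.

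\item[(H2)] Scaling the Higgs field defines an action $U\mapsto tU$ of $\C^\times$ on isomorphism classes of semisimple local systems. It preserves rank, irreducibility and Betti numbers, and it commutes with duals, tensor products and pullback. Its fixed points are the local systems that underlie variations. (See Lemma 2.2 and Corollary 4.2 of \cite{Si}.)
\end{description}

Since $n\ge2$, the lattice $\G$ is integral in the following sense. Up to conjugation and finite index, $\G$ lies in $\PGL_{n+1}(K)$ for a number field $K\subset\C$ and preserves an $\mathcal{O}_K$-lattice $L\subset\mathfrak{sl}_{n+1}(K)$. Moreover, $L\otimes_\sigma\C$ underlies a variation for every embedding $\sigma:K\to\C$. This is Theorem 1.3.1 of Baldi--Ullmo \cite{BU}, which rests on \cite{Si} and \cite{EG}; see also \cite{BFMS}.

We shrink $\G$ so that it acts trivially on $L/3L$. Keeping the new $N$ fixed, we then shrink $Q$ so that it acts trivially on the finite group $H^*(N,\F_3)$.

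\begin{definition}[{\bf Regular local systems}]
Let $\lambda$ be a strictly dominant weight of $\PGL_{n+1}$ and let $V_\lambda$ be the irreducible representation over $K$ with highest weight $\lambda$. A {\em regular local system} is one of the form $V_\lambda\otimes_\sigma\C$.
\end{definition}

The adjoint representation is faithful and self-dual, so $V_\lambda$ is a summand of some $(L\otimes K)^{\otimes a}$. Hence every regular local system underlies a variation. Also, $L_\lambda:=V_\lambda\cap L^{\otimes a}$ is a $\G$-invariant lattice, and $\G$ acts trivially on $L_\lambda/3L_\lambda$.

The reason for asking that $\lambda$ be strictly dominant is the classical vanishing theorem \cite{BW,VZ}: if $V$ is a regular local system and $\G'<\G$ has finite index, then
\begin{equation}\label{eq:vanishing}
H^j(\G',V)=0\quad\text{for all } j\neq n.
\end{equation}
The references treat the given embedding $K\subset \C$. This suffices, since Betti numbers do not depend on $\sigma$.

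Let $M_\lambda$ be the quotient of $H^*(N,L_\lambda)$ by its torsion subgroup. It is a free abelian group of finite rank on which $Q$ acts.

\begin{lemma}\label{lemma:faithful}
The image of $Q$ in each $\GL(M_\lambda)$ is torsion-free, and no nontrivial element of $Q$ acts trivially on every $M_\lambda$. In particular, $Q$ is residually finite.
\end{lemma}

\begin{proof}
The group $Q$ acts trivially on $H^*(N,L_\lambda/3)=H^*(N,\F_3)\otimes L_\lambda/3$. It therefore acts trivially on the submodule $H^*(N,L_\lambda)/3$, and on the quotient $M_\lambda/3$ of that submodule. Minkowski's lemma gives the first assertion.

For the second we use the Reidemeister trace. Fix $g\in\G$ and a finite free $\Z N$-resolution $P_\bullet$ of $\Z$. Choose an augmentation-preserving chain map $\phi:P_\bullet\to P_\bullet$ with $\phi(\nu x)=g^{-1}\nu g\,\phi(x)$ for $\nu\in N$. For any representation $V$ of $\G$, the action of $g$ on $H^*(N,V)$ is induced by the map $c\mapsto g\circ c\circ\phi$ on $\Hom_N(P_\bullet,V)$. Writing $\phi$ in a basis, we find finitely many elements $\gamma_a\in gN$ and integers $n_a$, independent of $V$, such that
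\[
\sum_q(-1)^q\tr\big(g\,|\,H^q(N,V)\big)=\sum_a n_a\tr(\gamma_a\,|\,V).
\]
Suppose that $g\notin N$ acts trivially on every $M_\lambda$. Then
\begin{equation}\label{eq:trace}
\chi(N)\dim V_\lambda=\sum_a n_a\tr(\gamma_a\,|\,V_\lambda)
\end{equation}
for every strictly dominant $\lambda$.

The $\gamma_a$ are nontrivial, and they are semisimple because $\G$ is cocompact. Characters separate semisimple conjugacy classes. So there is a finite complex linear combination $\psi$ of characters of algebraic representations $U_b$ of $\PGL_{n+1}$ with $\psi(1)=1$ and $\psi(\gamma_a)=0$ for all $a$. If $\lambda$ is far enough from the walls of the Weyl chamber, then all the highest weights occurring in the $V_\lambda\otimes U_b$ are strictly dominant, and so \eqref{eq:trace} holds for each $V_\lambda\otimes U_b$. Taking the linear combination given by $\psi$ yields $\chi(N)\dim V_\lambda=0$, a contradiction.
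\end{proof}

\subsection{Growth of Betti numbers}

Choose a descending chain of normal subgroups $Q_i\triangleleft Q$, of finite index $d_i$, with trivial intersection. Let $X_i\to X$ be the corresponding covers. For every representation $U$ of $Q$ we have
\begin{equation}\label{eq:approx}
\lim_{i\to\infty}\frac{\dim H^j(Q_i,U)}{d_i}=b_j^{(2)}(Q)\cdot\rk U,
\end{equation}
where $b_j^{(2)}(Q)$ is the $j$th $L^2$-Betti number. Indeed, L\"uck's approximation theorem \cite{Lu}, extended to complex coefficients by Jaikin-Zapirain \cite{Ja}, identifies the limit with the $U$-twisted $L^2$-Betti number. Boschheidgen and Jaikin-Zapirain \cite{BJ} prove that for sofic groups, and so for residually finite ones, this is $\rk U$ times the untwisted number.

We shall feed \eqref{eq:approx} into the spectral sequence
\begin{equation}\label{eq:ss}
E_2^{j,q}=H^j(Q_i,H^q(N,U))\Longrightarrow H^{j+q}(X_i,U)
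\end{equation}
of a representation $U$ of $\G$.

\begin{proposition}\label{prop:concentration}
The number $b_j^{(2)}(Q)$ is zero for $j\ne m$, and $\beta:=b^{(2)}_m(Q)$ is positive. If $V$ is a regular local system, then $H^q(N,V)=0$ for $q\neq k$.
\end{proposition}

\begin{proof}
Let $j_0$ and $j_1$ be the least and greatest $j$ with $b_j^{(2)}(Q)\neq0$. Let $q_0$ and $q_1$ be the least and greatest $q$ with $H^q(N,V)\neq0$. These exist because $\chi(Q)$ and $\chi(N)$ are nonzero.

Take $U=V$ in \eqref{eq:ss}. By \eqref{eq:approx}, the terms outside the rectangle $[j_0,j_1]\times[q_0,q_1]$ have dimension $o(d_i)$, while those at the corners $(j_0,q_0)$ and $(j_1,q_1)$ have dimension comparable to $d_i$. A differential with one end at either of these corners has its other end outside the rectangle. So both corners contribute to the abutment for large $i$, and \eqref{eq:vanishing} gives $j_0+q_0=n=j_1+q_1$. Thus $j_0=j_1$ and $q_0=q_1$. Poincar\'e duality for $Q$ forces $j_0=m$, and then $q_0=k$.
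\end{proof}

We record two consequences. The first is that for any representation $U$ of $\G$, all columns of \eqref{eq:ss} other than $j=m$ have dimension $o(d_i)$. So $p^*:H^m(Q_i,U^N)\to H^m(X_i,U)$ has kernel and cokernel of dimension $o(d_i)$, and
\begin{equation}\label{eq:detect}
\dim H^m(X_i,U)=\beta\,\dim(U^N)\,d_i+o(d_i).
\end{equation}
The Betti numbers of the $X_i$ therefore detect whether $N$ acts trivially on $U$.

For the second, let $V$ be a regular local system and put $W=H^k(N,V)$. If $U$ is a representation of $Q$, then the spectral sequence of $V\otimes U$ has a single row. In particular
\begin{equation}\label{eq:hom}
H^k(X,V\otimes U^*)=\Hom_Q(U,W).
\end{equation}
Let $\tau\in H^k(X,V\otimes W^*)$ be the class that corresponds to the identity of $W$. Then
\begin{equation}\label{eq:iso}
H^j(Q,W\otimes U)\longrightarrow H^{j+k}(X,V\otimes U),\qquad a\mapsto p^*a\cup\tau,
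\end{equation}
is an isomorphism for all $j$. The same holds for $Q_i$ and $X_i$.

\subsection{Hodge structures on the cohomology of the fiber}

If $p$ were a smooth projective morphism, the next statement would be classical. In our situation it comes from \eqref{eq:detect} and Simpson's $\C^\times$-action.

\begin{proposition}\label{prop:vhs}
Let $V$ be a regular local system, regarded as a variation. Then $W=H^k(N,V)$ underlies a variation on $X$ for which $\tau$ has type $(0,0)$.
\end{proposition}

\begin{proof}
Let $U\subset W$ be an irreducible subrepresentation and let $t\in\C^\times$. By (H2) and \eqref{eq:detect}, the irreducible representation $tU$ is again trivial on $N$. Since $tV\cong V$, the spaces $H^k(X,V\otimes (tU)^*)$ and $H^k(X,V\otimes U^*)$ have the same dimension. So by \eqref{eq:hom}, $tU$ also embeds in $W$. The $\C^\times$-orbit of $U$ is therefore finite. As $\C^\times$ is divisible, this orbit is a point, and so $U$ underlies a variation.

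Let $S\subset W$ be the sum of all the irreducible subrepresentations. By \eqref{eq:hom},
\[
S=\bigoplus_U U\otimes H^k(X,V\otimes U^*),
\]
where the sum is over isomorphism classes. The right side is a variation, for which the restriction $\tau_S\in H^k(X,V\otimes S^*)$ of $\tau$ has type $(0,0)$. It remains to show that $S=W$.

The polarization of $V$ and Poincar\'e duality for $N$ give $W$ a nondegenerate $Q$-invariant Hermitian form, up to a scalar factor. Under the isomorphism $H^m(Q_i,W)\cong H^n(X_i,V)$ of \eqref{eq:iso}, the intersection form on the left is a nonzero multiple of the one on the right. Put $R=S\cap S^\perp$, and consider the subspaces
\[
R_i\subset S_i\subset I_i\subset H^n(X_i,V).
\]
Here $R_i$ and $S_i$ are the images of $H^m(Q_i,R)$ and $H^m(Q_i,S)$, and $I_i:=H^m(X_i,S)\cup\tau_S$.

The subspace $I_i$ is a Hodge substructure, and all of $H^n(X_i,V)$ is primitive by \eqref{eq:vanishing}. So the intersection form is nondegenerate on $I_i$, by the Hodge--Riemann relations. On the other hand $R_i$ is orthogonal to $S_i$, and $S_i$ has codimension $o(d_i)$ in $I_i$. Hence $\dim R_i=o(d_i)$.

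The kernel of $H^m(Q_i,R)\to H^m(Q_i,W)$ is a quotient of $H^{m-1}(Q_i,W/R)$, which has dimension $o(d_i)$. So $\dim R_i=\beta\,\rk(R)\,d_i+o(d_i)$, and we conclude that $R=0$. The subrepresentation $S^\perp$ thus has no irreducible subrepresentation. It is therefore zero, and $S=W$.
\end{proof}

\section{From a group extension to a holomorphic map}\label{sect:period}

The variations just constructed have period maps. In this section we use them to prove the following.

\begin{proposition}[{\bf A holomorphic model}]\label{prop:model}
There exist a normal projective variety $Y$ of dimension $m$ and a surjective morphism $s:X\to Y$ such that:
\begin{enumerate}
\item[(i)] The fibers of $s$ are connected and of dimension $k$.
\item[(ii)] The cover $X_N\to X$ is pulled back from an unramified $Q$-cover $\widetilde Y\to Y$.
\item[(iii)] There is a variation $\Mb$ on $X$, with monodromy factoring through $Q$, whose Hodge bundles $\Mb^r$ descend to $Y$ and for which $\eta:=\sum_r r\,c_1(\Mb^r)$ is an ample class on $Y$.
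\end{enumerate}
\end{proposition}

\subsection{The period map}\label{subsect:period}

Take a finite set of strictly dominant weights, and let $\Mb$ be the sum of the corresponding $M_\lambda\otimes_\Z\C$. This is a sum of representations $H^k(N,V)$ with $V$ regular, so it is a variation by Proposition~\ref{prop:vhs}. Its monodromy group $\Lambda$ preserves a lattice and is torsion-free. Hence $\Lambda$ acts freely and properly discontinuously on the period domain $D$. Let
\[
X\xrightarrow{\ s\ }Y\longrightarrow\Lambda\backslash D
\]
be the Stein factorization of the period map. The local system $\Mb$ is trivial on each fiber of $s$.

The Hodge bundles are defined on $\Lambda\backslash D$, and hence on $Y$. By Griffiths \cite{Gr}, the Chern form of $\bigotimes_r(\det\Mb^r)^{\otimes r}$ is positive on horizontal directions. We denote this form also by $\eta$. On $X$ it is a positive multiple of $\xi\mapsto\|\theta(\xi)\|^2$, where $\theta$ is the Higgs field of $\Mb$. It follows that $\eta^{\dim T}[T]>0$ for every irreducible subvariety $T$ of the Moishezon space $Y$. By the Nakai--Moishezon criterion, $Y$ is projective and $\eta$ is ample.

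Enlarging the set of weights shrinks the closed subvariety $X\times_YX$ of $X\times X$. We choose the set so that this subvariety is minimal. Then {\em every} $M_\lambda$ is trivial on every fiber of $s$, and by Lemma~\ref{lemma:faithful} so is the cover $X_N\to X$. This cover is then trivial over a neighborhood of each fiber. Since $s$ is proper with connected fibers, the cover descends to $Y$. We have proved (ii) and (iii).

An irreducible component $Z$ of a fiber lifts to a compact subvariety of $X_N$, and $\omega^{\dim Z}$ has positive integral on it. Since $X_N$ is a classifying space for $N$, this shows that $\dim Z\le k$. To finish the proof of Proposition~\ref{prop:model} it now suffices to show that $\dim Y\le m$.

\subsection{A plurisubharmonic function}

The next lemma is a form of Eyssidieux's observation \cite{Ey} that variations of Hodge structure lead to K\"ahler hyperbolicity. We include a proof.

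\begin{lemma}\label{lemma:psh}
There are a smooth function $\varphi$ on $X_N$ and constants $c,C>0$ such that $|d\varphi|\le C$ and $c\,\eta\le dd^c\varphi\le C\omega$.
\end{lemma}

\begin{proof}
Let $v$ be a nonzero flat section of a variation, with Hodge norm $\|v\|$. Fix a tangent vector $\xi$ of type $(1,0)$ and write $\theta$ for $\theta(\xi)$. The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is unitary and the Higgs field is $\nabla$-holomorphic. So
\[
\partial_\xi\|v\|^2=-2\langle\theta v,v\rangle,\qquad
\partial_\xi\partial_{\bar\xi}\|v\|^2=2\|\theta v\|^2+2\|\theta^*v\|^2,
\]
and therefore
\begin{equation}\label{eq:levi}
\partial_\xi\partial_{\bar\xi}\log\|v\|^2
=2\,\frac{\operatorname{dist}(\theta v,\C v)^2+\operatorname{dist}(\theta^* v,\C v)^2}{\|v\|^2}.
\end{equation}

On $X_N$ the local system $\Mb$ is constant, say of rank $\rho$. Fix a constant positive definite Hermitian form $h_0$ on it, with orthonormal basis $e_1,\dots,e_\rho$. For $1\le j\le\rho$, let $v_j$ be the tuple of all the products $e_I=e_{i_1}\wedge\dots\wedge e_{i_j}$ with $i_1<\dots<i_j$. This is a flat section of a sum of copies of $\wedge^j\Mb$, and its Hodge norm does not depend on the choice of $h_0$-orthonormal basis. Put
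\[
\varphi:=\sum_j\log\|v_j\|^2.
\]
The Higgs field is bounded, because $X$ is compact. So the formulas above give the two upper bounds.

For the lower bound, fix a point of $X_N$. Choose the $e_a$ to be orthogonal for the Hodge metric at that point as well, with nonincreasing Hodge norms. Let $(\theta_{ab})$ be the matrix of $\theta$ in the basis $e_a/\|e_a\|$. The largest entry of $v_j$ is $e_{[j]}=e_1\wedge\dots\wedge e_j$, so that $\|e_{[j]}\|^2\ge2^{-\rho}\|v_j\|^2$. Moreover
\[
\operatorname{dist}(\theta v_j,\C v_j)^2\ \ge\ \operatorname{dist}(\theta e_{[j]},\C e_{[j]})^2
=\|e_{[j]}\|^2\sum_{a\le j<b}|\theta_{ba}|^2,
\]
and similarly for $\theta^*$. Summing \eqref{eq:levi} over $j$ gives
\[
\partial_\xi\partial_{\bar\xi}\varphi\ \ge\ 2^{1-\rho}\sum_{a\neq b}|\theta_{ab}|^2.
\]
Now $\theta$ is nilpotent, and a nonzero nilpotent matrix is not diagonal. The nilpotent matrices of norm one form a compact set. So the right side is at least $\|\theta\|^2$ times a positive constant depending only on $\rho$.
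\end{proof}

\subsection{The dimension of the fibers}

We shall use twice the following device of Kresch and Vistoli \cite{KV}. If the fibers of $s$ have dimension at most $d$, then $X$ contains a smooth complete intersection of $d$ ample hypersurfaces that is finite over $Y$. Indeed, containing a given subvariety of positive dimension imposes at least $e+1$ conditions on the hypersurfaces of degree $e$ in a projective embedding of $X$. The components of the fibers move in a family of dimension at most $\dim Y$. So a general hypersurface of large degree contains no fiber component of positive dimension, and we may iterate.

\begin{lemma}\label{lemma:bigfiber}
Some fiber of $s$ has dimension $k$. The class $\eta$ vanishes in $H^2(X_N;\C)$.
\end{lemma}

\begin{proof}
Suppose that all fibers have dimension at most $k-1$. Then there is a smooth complete intersection $X'\subset X$ of dimension $m+1$ that is finite over $Y$. Write $X'_N$ and $X'_i$ for its preimages in $X_N$ and $X_i$.

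The class $\eta$ is ample on $X'$, so $\eta+dd^cf$ is a K\"ahler form for some smooth function $f$ on $X'$. By Lemma~\ref{lemma:psh}, $dd^c(c^{-1}\varphi+f)$ is a K\"ahler form on $X'_N$ that is bi-Lipschitz to $\omega$ and has a bounded primitive. Gromov \cite{Gro} proved that a complete K\"ahler manifold whose K\"ahler form has a bounded primitive has no reduced $L^2$-cohomology outside the middle degree. Reduced $L^2$-cohomology is a bi-Lipschitz invariant, so that of $(X'_N,\omega)$ vanishes in degree $m$. By \cite{Lu} we get $b_m(X_i')=o(d_i)$. But $b_m(X_i')=b_m(X_i)$ by the Lefschetz hyperplane theorem, and this contradicts \eqref{eq:detect}.

So some fiber has a component $Z$ of dimension $k$. Its lift to $X_N$ has nonzero class in $H_{2k}(N;\C)$. By Poincar\'e duality for $N$, the restriction $H^*(X_N;\C)\to H^*(Z;\C)$ is then injective. Since $\eta$ comes from $Y$, it vanishes on $Z$.
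\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
By \S\ref{subsect:period}, we need only show that $\dim Y\le m$. Put $J_i:=p^*H^m(Q_i,\C)\subset H^m(X_i;\C)$, a space of dimension $\beta d_i+o(d_i)$. Consider the multiplicative filtration of $H^*(X_i;\C)$ defined by \eqref{eq:ss}. The elements of $J_i$ have filtration at least $m$, and $\eta$ has filtration at least $1$ by Lemma~\ref{lemma:bigfiber}. So $\eta\cup J_i$ has filtration at least $m+1$. By Proposition~\ref{prop:concentration}, it has dimension $o(d_i)$.

Let $Y_i:=Q_i\backslash\widetilde Y$. By (ii), the map $p$ factors through $Y$ up to homotopy, so that $J_i\subset s^*H^m(Y_i;\C)$. The decomposition theorem \cite{BBD} embeds the intersection cohomology $IH^*(Y_i;\C)$ in $H^*(X_i;\C)$ as an $H^*(Y_i;\C)$-submodule. This submodule contains $1$, and hence contains $J_i$. If $\dim Y>m$, then $\eta$ is injective on $IH^m(Y_i;\C)$ by the hard Lefschetz theorem \cite{BBD}. For large $i$ this contradicts the previous paragraph.
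\end{proof}

\section{The discriminant of the holomorphic model}\label{sect:smooth}

We do not yet know that the general fiber of $s$ has the cohomology of $N$. Singular fibers produce vanishing cycles, and these might have no cohomology on $\widetilde Y$; compare the questions raised by Koll\'ar and Pardon \cite{KP}. We get around this by comparing Hodge numbers, with coefficients in the tensor powers of $\Mb$. The outcome is the following.

\begin{proposition}\label{prop:smooth}
The discriminant of the morphism $s$ of Proposition~\ref{prop:model} contains no divisor.
\end{proposition}

\subsection{Hodge theory of the base}

Choose a smooth complete intersection $X''\subset X$ of dimension $m$ such that $\pi:=s|_{X''}$ is finite. Since $Y$ is normal, the trace makes $\Qb_Y$ a summand of $\pi_*\Qb_{X''}$. The perverse sheaf $\pi_*\Qb_{X''}[m]$ is an intersection complex. So $\Qb_Y[m]$ is the intersection complex of $Y$, and $Y$ and $\widetilde Y$ satisfy Poincar\'e duality over $\Qb$.

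\begin{lemma}\label{lemma:acyclic}
The space $\widetilde Y$ is rationally acyclic. Hence $H^*(Y,U)=H^*(Q,U)$ for every representation $U$ of $Q$.
\end{lemma}

\begin{proof}
Let $a\in H^j(\widetilde Y;\C)$ be nonzero, and choose a compactly supported class $b$ with $\int_{\widetilde Y} a\cup b\neq0$. Then $\int_{X_N}s^*a\cup\omega^k\cup s^*b\neq0$. So $H^{j+2k}(N;\C)\neq0$, which forces $j=0$.
\end{proof}

Let $U$ be a variation on $X$ whose monodromy factors through $Q$. It is constant along the fibers of $s$, by the theorem of the fixed part, so that its Hodge filtration descends to $Y$. Let $\Omega_Y^{[j]}$ be the sheaf of holomorphic $j$-forms on $Y_\reg$, pushed forward to $Y$. Since $s$ and $\pi$ are equidimensional, sections of this sheaf pull back to holomorphic forms on $X$ and on $X''$.

The trace makes the filtered complex $\Omega^{[\bullet]}_Y\otimes U$ a filtered direct summand of $\pi_*(\Omega^\bullet_{X''}\otimes U)$. It is therefore a resolution of $U$ whose spectral sequence degenerates at $E_1$. The same applies to the conjugate variation. So $H^*(Y,U)$ is a Hodge structure, being a summand of $H^*(X'',U)$, and $s^*:H^*(Y,U)\to H^*(X,U)$ is a morphism of Hodge structures.

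We keep track of Hodge numbers with a variable $y$. Put
\[
[U]_y:=\sum_r y^r[U^r],\qquad
\Omega_X(y):=\sum_j(-y)^j[\Omega_X^j],\qquad
\Omega_Y(y):=\sum_j(-y)^j[\Omega_Y^{[j]}].
\]
By degeneration, $\sum_{j,r}(-1)^jy^r\dim\operatorname{Gr}_F^rH^j(X,U)$ is the coherent Euler characteristic $\chi(X,[U]_y\,\Omega_X(y))$, and likewise for $Y$.

Now fix a regular local system $V$ and let $W=H^k(N,V)$. By \eqref{eq:iso}, Proposition~\ref{prop:vhs} and Lemma~\ref{lemma:acyclic}, the map $a\mapsto s^*a\cup\tau$ is an isomorphism of Hodge structures from $H^j(Y,W\otimes U)$ to $H^{j+k}(X,V\otimes U)$. Therefore
\begin{equation}\label{eq:chiy}
\chi\big(X,[V]_y[U]_y\,\Omega_X(y)\big)=(-1)^k\chi\big(Y,[W]_y[U]_y\,\Omega_Y(y)\big).
\end{equation}

\subsection{An identity of Chern numbers}

Let $Z$ be a general fiber of $s$, and let $K_Y$ be the class of a canonical Weil divisor of $Y$.

\begin{lemma}\label{lemma:chern}
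We have $\big(c_{k+1}(X)\,\eta^{m-1}\big)[X]+c_k(X)[Z]\,\big(K_Y\cdot\eta^{m-1}\big)=0$.
\end{lemma}

\begin{proof}
Let $\td_*$ be the Riemann--Roch transformation of Baum, Fulton and MacPherson \cite{BFM}. It takes coherent sheaves to rational homology classes, it is compatible with tensoring by vector bundles, and on the smooth locus it is given by $\ch\cdot\td$. Define an element of $H_*(Y;\Qb)[y^{\pm1}]$ by
\[
\kappa:=s_*\big(\ch[V]_y\cap\td_*\Omega_X(y)\big)-(-1)^k\ch[W]_y\cap\td_*\Omega_Y(y),
\]
and let $\kappa_j$ be its component in $H_{2j}$. Equation \eqref{eq:chiy} with $U=\Mb^{\otimes a}$ says that $\kappa$ pairs to zero with $(\ch[\Mb]_y)^a$ for every $a\geq0$. Let $u$ be obtained from $\ch[\Mb]_y$ by removing its term of degree zero. Then $\kappa$ pairs to zero with every $u^a$ as well.

Put $\eps=1-y$. Since $\Mb$ is flat, the component of $u$ in $H^2$ is
\[
u_1=\sum_ry^rc_1(\Mb^r)=-\eps\,\eta+O(\eps^2).
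\]
Taking $a=m$ gives $\kappa_m\cdot u_1^m=0$. As $\eta$ is ample, this means that $\kappa_m=0$. Taking $a=m-1$ then gives
\begin{equation}\label{eq:kappa}
\kappa_{m-1}\cdot u_1^{m-1}=0.
\end{equation}

It remains to find the leading terms in $\eps$. If $x_1,\dots,x_n$ are the Chern roots of $T_X$, then
\[
\ch\Omega_X(y)\cdot\td X=\prod_a\frac{x_a(1-ye^{-x_a})}{1-e^{-x_a}}
=\prod_a\Big(x_a+\eps\,\frac{x_a}{e^{x_a}-1}\Big).
\]
The component of this class in $H^{2(n-j)}$ is $\eps^jc_{n-j}(X)+O(\eps^{j+1})$. Since $V$ is flat, $\ch[V]_y=\rk V+O(\eps)$. The same computation applies to $W$ on $Y_\reg$, and classes in $H_{2m}(Y)$ and $H_{2m-2}(Y)$ are determined by their restrictions to $Y_\reg$. We find that
\begin{align*}
\kappa_m&=\eps^m\big(\rk V\cdot c_k(X)[Z]-(-1)^k\rk W\big)[Y]+O(\eps^{m+1}),\\
\kappa_{m-1}&=\eps^{m-1}\big(\rk V\cdot s_*c_{k+1}(X)+(-1)^k\rk W\cdot K_Y\big)+O(\eps^{m}).
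\end{align*}
The first line shows that $(-1)^k\rk W=\rk V\cdot c_k(X)[Z]$. Substitute this in the second line. The lemma is then the vanishing of the coefficient of $\eps^{2m-2}$ in \eqref{eq:kappa}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Let $C\subset Y$ be the intersection of $m-1$ general very ample divisors whose classes are multiples of $\eta$; if $m=1$ then $C=Y$. This is a smooth curve in $Y_\reg$. By Bertini's theorem $X_C:=s^{-1}(C)$ is smooth of dimension $k+1$, and its normal bundle in $X$ is the pullback of the normal bundle of $C$ in $Y$. So $T_{X_C}-s^*T_C=T_X-s^*T_Y$ in the $K$-theory of $X_C$. Since products of two classes of degree $2$ from $C$ vanish, we get
\[
(-1)^{k+1}c_{k+1}(\Omega^1_{X_C}\otimes s^*T_C)=c_{k+1}(T_{X_C}-s^*T_C)=c_{k+1}(X)+c_k(X)\,s^*K_Y
\]
on $X_C$. By Lemma~\ref{lemma:chern}, this class has degree zero.

The differential of $X_C\to C$ is a section of the rank $k+1$ bundle $\Omega^1_{X_C}\otimes s^*T_C$, and its zero scheme $\Sigma$ lies in finitely many fibers. On $\Sigma$ the bundle is a quotient of $\Omega^1_X$, which is ample because $X$ has negative bisectional curvature. The degree of the top Chern class is the intersection number of the zero section with the normal cone of $\Sigma$. Fulton and Lazarsfeld \cite{FLa} proved that in an ample bundle on a projective scheme, a nonempty cone whose dimension equals the rank has positive intersection number with the zero section. So $\Sigma$ is empty.

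It follows that $s$ is a submersion at every point of $X_C$, so that $C$ misses the discriminant. But $C$ meets every divisor of $Y$.
\end{proof}

\section{Critical values of holomorphic maps}\label{sect:critical}

In this section $X$ is any closed complex hyperbolic manifold of dimension $n$. We first prove Theorem~\ref{theorem:critical}, and then assemble the proofs of the other two theorems.

\subsection{The curvature of a holomorphic submersion}

We scale the metric so that its curvature on vectors of type $(1,0)$ is
\begin{equation}\label{eq:curv}
R(a,\bar b)c=-\langle a,b\rangle c-\langle c,b\rangle a.
\end{equation}
We identify the real $(1,1)$-form $\frac{\sqrt{-1}}{2\pi}\sum h_{ij}\,dz_i\wedge d\bar z_j$ with the Hermitian form $h$, and we normalize $\omega$ by $\omega(a)=|a|^2$. The total Chern class of $X$ is then $(1-\omega)^{n+1}$.

\begin{proof}[Proof of Theorem~\ref{theorem:critical}]
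Put $m=\dim Y$ and $k=n-m$. Let $Y^\circ$ be the complement of the discriminant, put $X^\circ:=s^{-1}(Y^\circ)$, and suppose that the discriminant has codimension at least $2$.

On $X^\circ$ we have an orthogonal decomposition $T_X=T_s\oplus H$, where $T_s=\ker ds$. We call vectors in $T_s$ {\em vertical} and vectors in $H$ {\em horizontal}, and we write $a=a'+a''$ accordingly. We identify $H$ with the holomorphic quotient bundle $s^*T_Y$. The second fundamental form of $T_s$ is
\[
A(a,v):=(\nabla_av)''\qquad(a\in T_X,\ v\in T_s).
\]
By \eqref{eq:curv} and the formula for the curvature of a quotient bundle, the first Chern form of $H$ is $a\mapsto-m|a|^2-|a''|^2+|A(a,\cdot)|^2$. So the class $(m+1)\omega-s^*K_Y$ is represented on $X^\circ$ by the closed semipositive form
\begin{equation}\label{eq:Theta}
\Theta(a)=|a'|^2+|A(a,\cdot)|^2.
\end{equation}

Let $C\subset Y^\circ$ be a smooth complete curve and let $X_C=s^{-1}(C)$. Since $T_s$ has rank $k$, on $X_C$ we have
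\[
0=(-1)^{k+1}c_{k+1}(T_s)=\binom{n+1}{k+1}\omega^{k+1}-\binom{n+1}{k}\omega^k\,s^*K_Y.
\]
This says that $(m+1)\,\omega^{k+1}=(k+1)\,\omega^k\,s^*K_Y$, which is equivalent to $\int_{X_C}\Theta^{k+1}=0$. As $\Theta$ is semipositive, it has a null vector in every tangent space of $X_C$. By \eqref{eq:Theta} this vector $u$ is horizontal and satisfies $A(u,\cdot)=0$.

The discriminant has codimension at least $2$, so every tangent direction of $Y^\circ$ is tangent to such a curve $C$, for example to a complete intersection of large degree. We conclude that
\begin{equation}\label{eq:flat}
A(u,\cdot)=0\quad\text{for every horizontal vector } u.
\end{equation}

We now differentiate this identity. If $a$ is a holomorphic vector field and $v$ is a holomorphic vertical one, then $\nabla_{\bar b}\nabla_av=-R(a,\bar b)v$. So the tensor $A$ satisfies the Codazzi equation
\[
(\bar\partial_{\bar b}A)(a,v)=-\big(R(a,\bar b)v\big)''.
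\]
Let $u$ be a smooth horizontal field and $v$ a smooth vertical field, and take $a=u$ and $b=v$. By \eqref{eq:curv} the right side is $|v|^2u$. By \eqref{eq:flat} and the Leibniz rule, the left side is $-A(w,v)$, where $w$ is the vertical part of $\nabla_{\bar v}u$. So
\[
\langle A(w,v),u\rangle=-|u|^2|v|^2.
\]
This shows that for every horizontal vector $u\neq0$, the complex bilinear form $\langle A(\cdot,\cdot),u\rangle$ on $T_s$ is nondegenerate.

Let $Z$ be a component of a fiber over a point of $Y^\circ$. The bundle $H$ is trivial along $Z$, so it has a nowhere vanishing section $u$. The resulting nondegenerate form is an isomorphism $T_Z\cong T_Z^*$ of smooth complex vector bundles, and so $c_1(Z)=0$ in real cohomology. But $c_1(Z)=c_1(X)|_Z=-(n+1)\omega|_Z$, which is nonzero because $Z$ is compact of dimension $k\geq1$. This contradiction proves the theorem.
\end{proof}

\subsection{Proofs of the remaining theorems}

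\begin{proof}[Proof of Theorem~\ref{theorem:group}]
Suppose that $N$ and $Q$ are both nontrivial. After passing to a subgroup of finite index, Propositions~\ref{prop:model} and~\ref{prop:smooth} give a surjective morphism from $X$ onto a normal projective variety of dimension $m$, with $0<m<n$, whose discriminant contains no divisor. This contradicts Theorem~\ref{theorem:critical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:fiber}]
The universal cover of $E$ is contractible. It fibers over the universal cover $\widetilde B$ of $B$, with fiber a connected cover $F'$ of $F$. Fix a field, and let $a$ and $b$ be the top degrees in which $\widetilde B$ and $F'$ have nonzero homology over that field. The term $E^2_{a,b}$ of the Serre spectral sequence survives, and so $a=b=0$. Since this holds over every field, $\widetilde B$ is contractible, and then so is $F'$.

Thus $F$ and $B$ are aspherical, and $\pi_1(X)$ is an extension of $\pi_1(B)$ by $\pi_1(F)$, both of type F. By Theorem~\ref{theorem:group} one of these groups is trivial, so that $F$ or $B$ is contractible.

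For the last assertion, we may assume that the fiber is connected, after replacing the base by a finite cover. A closed manifold of positive dimension has the homotopy type of a finite complex and is not contractible.
\end{proof}

\begin{remark}[{\bf The real hyperbolic case}]
The K\"ahler structure of $X$ is used throughout, from Proposition~\ref{prop:vhs} onward. Our argument therefore does not decide whether a closed real hyperbolic $4$-manifold can fiber over a surface.
\end{remark}

\end{document}
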